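\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\AM}{\mathrm{AM}}
\newcommand{\rBP}{\widetilde{BP}}

\begin{document}
\title[Higher Artin--Mumford invariants]{Higher Artin--Mumford invariants of linear quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the solution of the Conner--Floyd conjecture by Ravenel and Wilson, we show that the Artin--Mumford invariant is the first of an infinite sequence of stable birational invariants, one for each chromatic height. They depend only on the homotopy type of a smooth projective variety. We prove that, at every prime, all of the higher ones are nonzero on suitable linear quotients $V/G$, see Theorem \ref{tMain}. The groups $G$ can be chosen so that their stable cohomology is detected by an abelian subgroup up to any prescribed degree. As an application to groups of Lie type, we show that $V/G$ is not retract rational for the simple groups $\mathrm{PSp}_{2n}(\FF_9)$, $n\ge 2$.
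\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, $V$ a faithful complex representation and $p$ a prime. The stable cohomology $H^*_{\mathrm s}(G,\ZZ/p)$ is the image of $H^*(G,\ZZ/p)$ in the Galois cohomology of $\CC(V)^G$. Its unramified part $H^*_{\mathrm{nr}}(G,\ZZ/p)$ obstructs the stable rationality of $V/G$, as in the examples of Saltman \cite{Sal}, Bogomolov \cite{Bog} and Peyre \cite{Pey}. Bogomolov and B\"ohning \cite{BB} prove that for iterated wreath products, and for a large class of groups related to them by isoclinism, stable cohomology is detected by abelian subgroups, so that this obstruction vanishes. Bogomolov, Petrov and Tschinkel \cite{BPT} conjecture that it vanishes for all finite simple groups. In degree $2$ this is a theorem of Kunyavski\u\i\ \cite{Kun}.

Our aim is to construct obstructions that are still available when the group cohomology carries none. They come from cohomology classes that live on the boundary of a compactification of $V/G$ and vanish at the generic point. Recall that Artin and Mumford \cite{AM} use the torsion of $H^3(X,\ZZ)$, or dually of $H_2(X,\ZZ)$, for a smooth projective variety $X$. In Brown--Peterson homology, the prime $p=v_0$ begins a sequence $v_0,v_1,v_2,\dots$. For $m\ge2$ we put
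\[
\AM_m(X)=\mathrm{im}\bigl(\{v_{m-2}\text{-power torsion in }BP_m(X)\}\longrightarrow H_m(X,\ZZ/p)\bigr).
\]
For $m=2$ this is the Artin--Mumford invariant modulo $p$. We prove the following.
\begin{itemize}
\item[(1)] Each $\AM_m$ is a stable birational invariant and vanishes on retract rational varieties (Theorem \ref{tInvariance}).
\item[(2)] For all $p$, $r\ge 2$ and $N$ there is a solvable group $G$ which has the mod $p$ cohomology of $(\ZZ/p)^r$ in degrees $\le N$, and for which $\AM_m(V/G)\neq0$ for all $3\le m\le r+1$ (Theorem \ref{tMain}).
\item[(3)] For $G=\mathrm{PSp}_{2n}(\FF_9)$, $n\ge2$, one has $\AM_3(V/G)\ne0$ at $p=3$ (Theorem \ref{tSymplectic}).
\end{itemize}
By (3), the conjecture of \cite{BPT} cannot be proved by establishing stable rationality. We do not decide that conjecture itself.

The closest earlier work concerns strong coniveau. Benoist and Ottem \cite{BO} showed that a class supported on a divisor need not be a Gysin image from a smooth projective variety of smaller dimension, and that the defect is a stable birational invariant; see also \cite{Voi}. We owe to them the idea of using constraints that hold for all cohomology classes of low degree on that smaller variety. Yagita \cite{Yag} formulated such constraints with Milnor operations. Ottem and Rennemo \cite{OR} gave the first rationally connected examples, in degree $3$ and with nontrivial Brauer group. The use of complex cobordism for questions about cycles on classifying spaces goes back to Totaro \cite{Tot}. The higher Brauer invariants of \cite{Ers} are different from ours, since they record what survives at the generic point.

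The paper is organized as follows. Section \ref{sInvariants} introduces the invariants. In Section \ref{sTuples} we attach relative bordism classes to commuting tuples in $G$. In Section \ref{sIsolated} we construct cohomology classes on the boundary that detect them, and obtain a criterion for nonvanishing. It is applied to solvable groups in Section \ref{sSolvable} and to groups of Lie type in Section \ref{sLie}.

\section{Torsion in bordism and stable rationality}\label{sInvariants}

Varieties are complex and irreducible. Ordinary homology and cohomology have coefficients in $\ZZ/p$ unless others are shown. We write $BP_*=\ZZ_{(p)}[v_1,v_2,\dots]$, with $|v_i|=2(p^i-1)$ and $v_0=p$, and put $I_n=(v_0,\dots,v_{n-1})$. The Thom map is denoted by $\mu\colon BP_*(Y)\to H_*(Y)$. An element is \emph{$v_n$-torsion} if it is killed by a power of $v_n$.

\begin{definition}
For a smooth projective variety $X$ and $m\ge2$, let $\AM_m(X)\subset H_m(X)$ be the image under $\mu$ of the $v_{m-2}$-torsion subgroup of $BP_m(X)$.
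\end{definition}

\begin{example}
We have $\rBP_2(X)=H_2(X,\ZZ_{(p)})$. Hence $\AM_2(X)=H_2(X,\ZZ)_{\mathrm{tors}}\otimes\ZZ/p$, which is dual to $H^3(X,\ZZ)[p]$.
\end{example}

The main topological input is the following form of the Conner--Floyd conjecture. It is due to Ravenel and Wilson \cite{RW}; for $p=2$ see the appendix of \cite{JW85}.

\begin{theorem}\label{tRW}
For $n\ge1$, the annihilator in $BP_*$ of a generator of $\rBP_n(K(\ZZ/p,n))\simeq\ZZ/p$ is $I_n$.
\end{theorem}

\begin{corollary}\label{cRW}
Let $Y$ be a CW complex. If $x\in BP_n(Y)$ is $v_j$-torsion for some $j\ge n$, then $\mu(x)=0$.
\end{corollary}

\begin{proof}
For $n=0$ this holds because the components of $Y$ span a free $BP_*$-summand. Let $n\ge1$ and suppose $\mu(x)\ne0$. Some map $Y\to K(\ZZ/p,n)$ then takes $x$ to a generator of the reduced group in Theorem \ref{tRW}. But no power of $v_j$ lies in $I_n$.
\end{proof}

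Let $\widetilde N^1H^m(X)$ be the span of the Gysin images $f_*y$, where $f\colon Y\to X$ is a morphism from a smooth projective variety with $\dim Y<\dim X$. These are the classes of strong coniveau at least one.

\begin{theorem}\label{tInvariance}
Let $X$ be smooth and projective and let $m\ge2$.
\begin{itemize}
\item[(1)] $\AM_m(X)$ pairs trivially with $\widetilde N^1H^m(X)$.
\item[(2)] If $f\colon X'\to X$ is a generically finite morphism of smooth projective varieties of degree prime to $p$, then $f_*$ maps $\AM_m(X')$ onto $\AM_m(X)$.
\item[(3)] $\AM_m(X)$ is a stable birational invariant.
\item[(4)] If a multiple of the diagonal of $X$ by an integer prime to $p$ has a decomposition, then $\AM_m(X)=0$. In particular this holds if $X$ is retract rational.
\end{itemize}
\end{theorem}

\begin{proof}
Let $f\colon Y\to X$ be a morphism of smooth projective varieties and put $c=\dim X-\dim Y$. Poincar\'e duality and pullback give a $BP_*$-linear map $f^!\colon BP_m(X)\to BP_{m-2c}(Y)$. It is compatible with $\mu$ and the corresponding map in ordinary homology.

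(1) Suppose that $c\ge1$ and that $x\in BP_m(X)$ is $v_{m-2}$-torsion. Then $f^!x$ is $v_{m-2}$-torsion of degree at most $m-2$. By Corollary \ref{cRW},
\[
\langle f_*y,\mu x\rangle=\pm\langle y,\mu f^!x\rangle=0 .
\]

(2) Here $c=0$, so both $f_*$ and $f^!$ preserve $\AM_m$. On $H_m(X)$ we have $f_*f^!=\deg f$.

(3) By weak factorization it suffices to treat a morphism $f\colon X'\to X$ which is a blowup along a smooth center or the projection from $X\times\PP^n$. The map $\AM_m(X')\to\AM_m(X)$ is onto, by (2) in the first case and because $f$ has a section in the second. In both cases
\[
H^m(X')=f^*H^m(X)+\widetilde N^1H^m(X').
\]
By (1), an element of $\AM_m(X')$ killed by $f_*$ pairs trivially with all of $H^m(X')$. Hence it is zero.

(4) By assumption $a\Delta=a(X\times x)+\sum n_i\Gamma_i$ in the Chow group, where $p\nmid a$ and no $\Gamma_i$ dominates the first factor. Let this act on $H^m(X)$, pulling back from the second factor. The term $X\times x$ acts as zero. Choose a resolution of $\Gamma_i$ that maps to a resolution $Y_i$ of $\mathrm{pr}_1(\Gamma_i)$. The action of $\Gamma_i$ then factors through the Gysin map of $Y_i\to X$. So $H^m(X)=\widetilde N^1H^m(X)$, and (1) applies. Retract rational varieties have such a decomposition with $a=1$, see \cite[\S1]{CTP}.
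\end{proof}

We write $\AM_m(V/G)$ for the invariant of any smooth projective model of $V/G$. By the no-name lemma it does not depend on the faithful representation $V$, and by \cite{BB} it depends only on the isoclinism class of $G$.

An unramified class of degree $m$ forces every stably birational variety to have dimension at least $m$. For $\AM_m$ the corresponding bound is exponential.

\begin{proposition}\label{pDimension}
If $m\ge3$ and $\AM_m(X)\ne0$, then $\dim X\ge1+p+\dots+p^{m-2}$.
\end{proposition}

\begin{proof}
Let $x\neq0$ be a $v_{m-2}$-torsion class. By \cite{JY}, $v_j$-torsion in $BP_*(X)$ implies $v_{j-1}$-torsion. So $x$ is killed by a regular sequence of length $m-1$. The Koszul complex shows that $BP_*(X)$ has projective dimension at least $m-1$.

By \cite{JW73}, the projective dimension is at most $m-2$ if and only if $BP_*(X)\to BP\langle m-3\rangle_*(X)$ is onto. So, by duality, $BP^j(X)\to BP\langle m-3\rangle^j(X)$ fails to be onto for some $j$. Put $b=1+p+\dots+p^{m-3}$. By Wilson's splitting theorem \cite{Wil} this map is onto for $j\le2b$. Hence $j\ge2b+1$. The homotopy of the fiber of $BP\to BP\langle m-3\rangle$ begins in degree $2(p^{m-2}-1)$. Therefore $X$ has cohomology in some degree at least $j+1+2(p^{m-2}-1)\ge2(b+p^{m-2})$.
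\end{proof}

\section{Bordism classes of commuting tuples}\label{sTuples}

Let $V$ be a direct sum of copies of the regular representation of $G$, and let $V^L$ be its free locus. Put $U=V^L/G$. Choose a smooth projective compactification $j\colon U\hookrightarrow X$ such that $D=X\setminus U$ is a simple normal crossing divisor. The phrase \emph{for large $V$} means that the number of copies is large enough. The codimension of $V\setminus V^L$ grows with this number. So, in any given range of degrees, $BP_*(U)=BP_*(BG)$ for large $V$.

Let $t_1\in BP_1(B\ZZ/p^e)\simeq\ZZ/p^e$ be the class of the standard loop. The \emph{toral class} is
\[
t=t_1\times\dots\times t_1\in\rBP_d\bigl(B(\ZZ/p^e)^d\bigr).
\]
A $d$-tuple of commuting $p$-elements of $G$ is, for suitable $e$, a homomorphism $\alpha\colon(\ZZ/p^e)^d\to G$. We write $t(\alpha)=\alpha_*t$. The next lemma is well known and goes back to Conner and Floyd.

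\begin{lemma}\label{lToral}
There is an integer $k=k(p,e,d)\ge1$ with $v_{d-1}^k\,t=0$.
\end{lemma}

\begin{proof}
The class $t_1$ is killed by a power of $I_1$. By induction it suffices to show the following: if $n\ge1$ and $x\in BP_*(Y)$ is killed by $I_n^s$, then $x\times t_1$ is $v_n$-torsion.

The space $B\ZZ/p^e$ is a circle bundle over $\CC\PP^\infty$ with Euler class $[p^e](z)$. Write $BP_*(Y\times\CC\PP^\infty)=\bigoplus_{i\ge0}BP_*(Y)\beta_i$, with $z\cap\beta_i=\beta_{i-1}$. The Gysin map to $BP_{*+1}(Y\times B\ZZ/p^e)$ sends $x\beta_0$ to $\pm x\times t_1$, and it kills the image of cap product with $[p^e](z)$.

Put $R=v_n^{-1}BP_*/I_n^s$. In $R[[z]]$, the series $[p^e](z)$ is a unit multiple of $z^{p^{ne}}$ plus a nilpotent element. It therefore divides a power $z^a$. After inverting $v_n$, the element $x\beta_0=z^a\cap x\beta_a$ thus lies in the image of cap product with $[p^e](z)$.
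\end{proof}

Now let $A=\prod_{i=1}^d\ZZ/p^{e_i}$ and let $\alpha\colon A\to G$ be a homomorphism. For an integer $l$ put $U_i=(\CC^l\setminus0)/(\ZZ/p^{e_i})$, the action being by scalars. This is the complement of the zero section in a line bundle over $\PP^{l-1}$. Let $X_i$ be the associated $\PP^1$-bundle, and put
\[
U_A=\prod U_i\ \subset\ X_A=\prod X_i .
\]
The module $BP_*(X_A)$ is free and concentrated in even degrees. In degrees less than $2l-1$, the group $\rBP_*(U_A)$ equals $\rBP_*(BA)$ and is torsion.

The variety $U_A$ is quasi-affine and carries an $A$-torsor. The associated vector bundle with fiber $V$ is globally generated. For large $V$, a general section avoids the nonfree locus. It defines a morphism $U_A\to U$ that pulls back the $G$-torsor $V^L\to U$ to the torsor induced by $\alpha$. Resolving indeterminacy gives morphisms
\begin{equation}\label{eRoof}
X_A\stackrel{\pi}{\longleftarrow}X'\stackrel{f}{\longrightarrow}X .
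\end{equation}
Here $X'$ is smooth and projective, $\pi$ is an isomorphism over $U_A$, and $D'=X'\setminus U_A$ is a simple normal crossing divisor.

Duality identifies $BP_*(X_A,U_A)$ with the $BP$-cohomology of $X_A\setminus U_A$, and similarly for $X'$. Pullback therefore gives a $BP_*$-linear map
\[
\pi^!\colon BP_*(X_A,U_A)\to BP_*(X',U_A).
\]
The boundary map $\partial$ to $BP_{*-1}(U_A)$ corresponds to the coboundary map to the compactly supported cohomology of $U_A$. Hence $\partial\pi^!=\partial$.

\begin{proposition}\label{pAbelian}
The following hold for large $V$.
\begin{itemize}
\item[(1)] For a given $x\in\rBP_*(BA)$, the class $\alpha_*x$ maps to zero in $BP_*(X)$.
\item[(2)] Let $A=(\ZZ/p^e)^d$ with $d\ge2$, and let $k$ be as in Lemma \ref{lToral}. For suitable $l$ there is a class $w'\in BP_{d+1}(X',U_A)$ with $\partial w'=t$ and $v_{d-1}^kw'=0$.
\end{itemize}
\end{proposition}

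\begin{proof}
(1) Choose $l$ with $2l-1>\deg x$. Then $x$ is a torsion class on $U_A$, so it vanishes on $X_A$. Thus $x=\partial y$ with $y\in BP_*(X_A,U_A)$. It follows that $\alpha_*x=\partial f_*\pi^!y$, which vanishes on $X$.

(2) Choose $l$ with $2l-1>d+1+k|v_{d-1}|$. As $BP_1(X_1)=0$, there is $c\in BP_2(X_1,U_1)$ with $\partial c=t_1$. Let $w_A\in BP_{d+1}(X_A,U_A)$ be the image of $c\times t_1\times\dots\times t_1$. Then $\partial w_A=t$. Also $p^ew_A=0$, because $d\ge2$.

The class $v_{d-1}^kw_A$ has boundary zero. So it lies in the cokernel of $BP_*(U_A)\to BP_*(X_A)$. In this degree the cokernel is $\rBP_*(X_A)$, which is torsion free. Hence $v_{d-1}^kw_A=0$, and we take $w'=\pi^!w_A$.
\end{proof}

In the situation of (2) we put $w(\alpha)=f_*w'\in BP_{d+1}(X,U)$. Thus
\begin{equation}\label{eW}
\partial w(\alpha)=t(\alpha),\qquad v_{d-1}^k\,w(\alpha)=0 .
\end{equation}
It will be important that $k$ depends neither on $G$ nor on $V$.

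\section{Isolated sets of elements}\label{sIsolated}

\begin{definition}\label{dIsolated}
Let $H\subset G$ be a subgroup and let $\varphi\colon H\to B$ be a homomorphism to a finite group. Let $S\subset H\setminus\ker\varphi$ be a set of $p$-elements, stable under conjugation by $H$. We call $S$ \emph{isolated} if
\begin{itemize}
\item[(a)] for $g\in G\setminus H$, no element of $S$ commutes with an element of $gSg^{-1}$;
\item[(b)] every $p$-element that commutes with an element of $S$ lies in $S\cup\ker\varphi$.
\end{itemize}
We write $\mathcal S$ for the union of the $G$-conjugates of $S$.
\end{definition}

By (a), the centralizer of any $s\in S$ is contained in $H$. For a $p$-element $h$ of that centralizer, (a) and (b) give
\begin{equation}\label{eDichotomy}
h\in\mathcal S\iff h\in S\iff\varphi(h)\ne1 .
\end{equation}

A class $\xi\in H^d(B)$ need not give a class on $G$. We shall see that it does give a class of degree $d+1$ on the pair $(X,U)$.

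\begin{lemma}\label{lExtension}
Let $M$ be a complex manifold with a normal crossing divisor $E$. Consider a $B$-torsor over $M\setminus E$ whose local monodromy groups have order prime to $p$. Then its characteristic class $\xi$ has a canonical extension to $H^d(M)$. The extension is compatible with holomorphic maps $(M',M'\setminus E')\to(M,M\setminus E)$.
\end{lemma}

\begin{proof}
Let $\widetilde M\to M$ be the normal branched cover extending the torsor. Then $M=\widetilde M/B$ and all stabilizers have order prime to $p$. So $H^*(M)$ equals the equivariant cohomology $H^*_B(\widetilde M)$, and we take the image of $\xi\in H^d_B(\mathrm{pt})$. By normality, holomorphic maps as in the statement lift to the branched covers.
\end{proof}

\begin{proposition}\label{pBoundary}
Let $S$ be isolated and let $\xi\in H^d(B)$, $d\ge2$. There is a class $u\in H^{d+1}(X,U)$ such that, for $\alpha\colon A=(\ZZ/p^e)^d\to G$ and $w(\alpha)$ as above,
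\[
\langle u,\mu w(\alpha)\rangle=
\begin{cases}
\pm\langle\xi,\mu t(\varphi\alpha)\rangle&\text{if }\alpha(A)\cap S\ne\emptyset,\\
0&\text{if }\alpha(A)\cap\mathcal S=\emptyset .
\end{cases}
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: a reduction near part of the boundary.} For $x\in D$, let $N_x$ be a small polydisc around $x$ adapted to $D$. A point of $V^L$ over $N_x\setminus D$ determines a local monodromy group $M_x\subset G$. This group is abelian, and it is generated by the inertia elements of the components of $D$ through $x$. Changing the point conjugates $M_x$.

Let $Z$ be the set of $x\in D$ for which $M_x$ meets $\mathcal S$. If $M_x$ contains $s\in S$, then $s$ is a product of powers of the $p$-parts of the inertia elements. By \eqref{eDichotomy}, one of these $p$-parts lies in $S$. So $Z$ is a union of components of $D$.

Let $x\in Z$. In each fiber of $V^L$ over $N_x\setminus D$, consider the points for which $M_x$ meets $S$. By (a) they form a single $H$-orbit. This defines a reduction of the $G$-torsor to $H$ over $N_x\setminus D$, and the reductions obtained from nearby points of $Z$ agree. They thus form a section over $Z$ of the direct image under $j$ of the sheaf of reductions. As $X$ is paracompact and $Z$ is closed, this section extends to an open neighborhood $N$ of $Z$. Shrinking $N$, we may assume that it is a union of polydiscs $N_x$, $x\in Z$, on which the reduction is the one just described.

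\medskip

\textbf{Step 2: definition of $u$.} Applying $\varphi$ gives a $B$-torsor $\mathcal T$ over $N\setminus D$. At a point of $N\setminus Z$, the local monodromy group misses $\mathcal S$ and is contained in some $M_x$ with $x\in Z$. By \eqref{eDichotomy}, its image in $B$ has order prime to $p$. So Lemma \ref{lExtension} gives a class $\xi(\mathcal T)\in H^d(N\setminus Z)$. Let $u_Z$ be its coboundary in
\[
H^{d+1}(N,N\setminus Z)=H^{d+1}(X,X\setminus Z),
\]
and let $u$ be the image of $u_Z$ in $H^{d+1}(X,U)$.

\medskip

\textbf{Step 3: the pairing.} Use the notation of \eqref{eRoof} and put $Z'=f^{-1}(Z)\subset D'$. The group $H^{d+1}(X',X'\setminus Z')$ is the direct sum of the cohomology groups with supports in the connected components $K$ of $Z'$. For each $K$, choose a connected open neighborhood $N_K\subset f^{-1}(N)$ that misses the other components. The $K$-component of $f^*u_Z$ is the coboundary of $\xi(f^*\mathcal T)\in H^d(N_K\setminus K)$.

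The local monodromy group at $x'\in X'$ is a $p$-group. It is contained in $M_{f(x')}$ and is conjugate to a subgroup of $\alpha(A)$. Call $K$ \emph{active} if this group meets $\mathcal S$ for some $x'\in K$. If $K$ is not active, then by \eqref{eDichotomy} the torsor $f^*\mathcal T$ extends over $N_K$. The $K$-component of $f^*u_Z$ is then zero. If $\alpha(A)\cap\mathcal S=\emptyset$, no component is active, and the second formula follows.

Now suppose $\alpha(A)\cap S\ne\emptyset$. Then $\alpha(A)\subset H$, and \eqref{eDichotomy} applies to all elements of $\alpha(A)$. The homomorphism $\alpha$ gives a second reduction to $H$, defined over all of $U_A$. Let $\mathcal T_\alpha$ be the resulting $B$-torsor. It extends over every point at which the local monodromy group misses $\mathcal S$. In particular, it extends over $X'\setminus Z'$ and over the components that are not active.

Let $K$ be active, and let $x'\in K$ be a point at which the local monodromy group meets $\mathcal S$. Computed inside $\alpha(A)$, this group meets $S$. So the two reductions agree near $x'$. As $N_K\setminus D'$ is connected, they agree on all of it.

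Comparing components, we find that $f^*u_Z$ is the coboundary of $\xi(\mathcal T_\alpha)\in H^d(X'\setminus Z')$. Therefore
\[
\langle u,\mu f_*w'\rangle=\pm\langle\xi(\mathcal T_\alpha),\mu\partial w'\rangle=\pm\langle\xi,\mu t(\varphi\alpha)\rangle .\qedhere
\]
\end{proof}

With $k$ as in Lemma \ref{lToral}, put $n(p,e,d)=d+1+k|v_{d-1}|$.

\begin{theorem}\label{tCriterion}
Let $S$ be isolated and let $d\ge2$. Let $\alpha_0,\alpha_1\colon A=(\ZZ/p^e)^d\to G$ be homomorphisms. Assume that
\begin{itemize}
\item[(i)] $\alpha_0(A)$ meets $S$, and $\mu t(\varphi\alpha_0)\ne0$ in $H_d(B)$;
\item[(ii)] $\alpha_1(A)$ misses $\mathcal S$, and $t(\alpha_0)=t(\alpha_1)$ in $BP_d(BG)$;
\item[(iii)] for every $c\in\rBP_{n(p,e,d)}(BG)$, some multiple $v_{d-1}^ac$ is a sum of classes coming from abelian $p$-subgroups of $G$.
\end{itemize}
Then $\AM_{d+1}(V/G)\ne0$. Moreover, for large $V$, some element of $\AM_{d+1}(X)$ pairs nontrivially with a cohomology class supported on $D$.
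\end{theorem}

\begin{proof}
Write $v=v_{d-1}$ and $n=n(p,e,d)$. The group $\rBP_n(BG)$ is finite. So one exponent $a$ and finitely many classes on abelian subgroups suffice in (iii), and we may take these classes to be reduced. Choose $V$ so large that Proposition \ref{pAbelian} applies to them and to $\alpha_0,\alpha_1$, and that $BP_*(U)=BP_*(BG)$ in degrees at most $n+a|v|$. Then
\[
v^aj_*\rBP_n(U)=0 .
\]

By (ii) and \eqref{eW}, the class $w(\alpha_0)-w(\alpha_1)$ has boundary zero. It therefore lifts to a class $w\in\rBP_{d+1}(X)$. By \eqref{eW} again, $v^kw$ vanishes in $BP_n(X,U)$, so it lies in $j_*\rBP_n(U)$. Thus $v^{k+a}w=0$, and $\mu w\in\AM_{d+1}(X)$.

By (i), there is $\xi\in H^d(B)$ with $\langle\xi,\mu t(\varphi\alpha_0)\rangle\ne0$. Let $u$ be the class of Proposition \ref{pBoundary}. Its image in $H^{d+1}(X)$ is supported on $D$, and its value on $\mu w$ is
\[
\langle u,\mu w(\alpha_0)\rangle-\langle u,\mu w(\alpha_1)\rangle\ne0 .\qedhere
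\]
\end{proof}

\section{Linear quotients with invariants in every degree}\label{sSolvable}

Condition (iii) concerns a single degree, which does not depend on $G$. So we can satisfy it by making $G$ look abelian in a long range of degrees, while keeping the orders of its $p$-elements bounded.

For $q=p^r$ and $Q=q^s$, let
\[
G_{r,s}=\left\{\begin{pmatrix}1&x&z\\0&1&y\\0&0&\lambda\end{pmatrix}\ :\ x\in\FF_q,\quad y,z\in\FF_Q,\quad\lambda\in\FF_Q^*\right\}.
\]
This is a solvable group. Its Sylow $p$-subgroup $P_{r,s}=\{\lambda=1\}$ is normal, of class two and of exponent dividing $p^2$. The entry $x$ defines a homomorphism $\varphi\colon G_{r,s}\to\FF_q\simeq(\ZZ/p)^r$. It is split by the subgroup $E=\{y=z=0,\ \lambda=1\}$.

\begin{theorem}\label{tMain}
Let $p$ be a prime, and let $r\ge2$ and $N\ge 1$. For all sufficiently large $s$, the group $G=G_{r,s}$ has the following properties.
\begin{itemize}
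\item[(1)] $\AM_m(V/G)\ne0$ for all $3\le m\le r+1$. The same holds for $P_{r,s}$.
\item[(2)] The map $\varphi$ induces an isomorphism on $H^i$ for $i\le N$. In these degrees $H^i_{\mathrm s}(G,\ZZ/p)$ is detected by the elementary abelian subgroup $E$, and $H^i_{\mathrm{nr}}(G,\ZZ/p)=0$ for $0<i\le N$.
\end{itemize}
\end{theorem}

\begin{proof}
We first use Quillen's weight argument \cite[\S11]{Qui}. The kernel of $\varphi$ is $K=\FF_Q^2\rtimes\FF_Q^*$, and $H^i(K)=H^i(\FF_Q^2)^{\FF_Q^*}$. For $i>0$, the characters of $\FF_Q^*$ on $H^i(\FF_Q^2)\otimes\overline{\FF}_p$ have the form $\lambda\mapsto\lambda^{\pm b}$, where $b$ is a nonempty sum of at most $i$ powers of $p$.

A positive multiple of $p^{rs}-1$ is not a sum of fewer than $rs(p-1)$ powers of $p$. Indeed, reduce the exponents modulo $rs$ and carry whenever $p$ terms are equal. This does not increase the number of terms, and it ends with the base $p$ expansion of $p^{rs}-1$.

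Hence $H^i(K)=0$ for $0<i<rs(p-1)$. By the Hochschild--Serre spectral sequence, $\varphi$ is an isomorphism on mod $p$ cohomology in degrees less than $rs(p-1)$. The reduced integral homology groups are finite. So the Atiyah--Hirzebruch spectral sequence gives
\begin{equation}\label{eRange}
\varphi_*\colon BP_i(BG)\stackrel{\sim}{\longrightarrow}BP_i(B\FF_q)\qquad\text{for }i<rs(p-1)-1 .
\end{equation}
Choose $s$ so that $rs(p-1)-1$ exceeds $N$ and all $n(p,2,d)$ with $2\le d\le r$.

\medskip

(1) Write the elements of $P_{r,s}$ as $(x,y,z)$. These are all the $p$-elements of $G$, and two of them commute if and only if $xy'=x'y$. Take $H=G$, $B=\FF_q$ and
\[
S=\{(x,0,z)\ :\ x\ne0\}.
\]
The subgroup $\{y=0,\ \lambda=1\}$ is the kernel of the projection to the lower right $2\times2$ block. So $S$ is stable under conjugation. A $p$-element that commutes with an element of $S$ has $y=0$, and therefore lies in $S\cup\ker\varphi$. Condition (a) of Definition \ref{dIsolated} is empty. Thus $S$ is isolated.

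Let $2\le d\le r$, and choose $x_1,\dots,x_d\in\FF_q$ linearly independent over $\FF_p$. Define $\alpha_0,\alpha_1\colon(\ZZ/p^2)^d\to G$ by the commuting tuples
\[
\bigl((x_i,0,0)\bigr)_{i=1}^d\qquad\text{and}\qquad\bigl((x_i,x_i,0)\bigr)_{i=1}^d .
\]
We check the hypotheses of Theorem \ref{tCriterion}.
\begin{itemize}
\item[(i)] The first tuple lies in $S$. A product of $d$ linear forms dual to the $x_i$ is nonzero on $\mu t(\varphi\alpha_0)$.
\item[(ii)] Every element in the image of $\alpha_1$ has $y=x$, so this image misses $S$. Since $\varphi\alpha_0=\varphi\alpha_1$, the isomorphism \eqref{eRange} gives $t(\alpha_0)=t(\alpha_1)$.
\item[(iii)] By \eqref{eRange}, every class of degree $n(p,2,d)$ comes from $E$.
\end{itemize}
Hence $\AM_{d+1}(V/G)\ne0$. The statement for $P_{r,s}$ follows from Theorem \ref{tInvariance}(2).

\medskip

(2) A class of degree $i\le N$ has the form $\varphi^*a$, where $a$ is its restriction to $E$. If $a$ vanishes in stable cohomology, so does $\varphi^*a$. This gives detection by $E$. Unramified classes restrict to unramified classes, and $E$ has none in positive degrees.
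\end{proof}

\begin{corollary}\label{cConiveau}
For every prime $p$ and every $m\ge3$, there is a smooth projective unirational variety $X$ with a class in $H^m(X,\ZZ/p)$ that is supported on a divisor but does not lie in $\widetilde N^1H^m(X)$. Moreover, $X$ can be chosen so that every variety stably birational to it has dimension at least $1+p+\dots+p^{m-2}$.
\end{corollary}

\begin{proof}
Take $r=m-1$ in Theorem \ref{tMain}. Combine the last assertion of Theorem \ref{tCriterion} with Theorem \ref{tInvariance} and Proposition \ref{pDimension}.
\end{proof}

\begin{remark}
A class in $\widetilde N^1H^m$ is killed by every product of $m-1$ Milnor operations. This test cannot detect the classes of Corollary \ref{cConiveau}. Being supported on a divisor, they lift to the motivic cohomology group $H^{m,m-1}(X,\ZZ/p)$, by the norm residue theorem. A product of $m-1$ Milnor operations maps this group to a group $H^{a,b}$ with $a>2b$, which is zero.
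\end{remark}

\section{Applications to finite groups of Lie type}\label{sLie}

For $d=2$, condition (iii) of Theorem \ref{tCriterion} holds for every finite group.

\begin{lemma}\label{lHeightOne}
For every $c\in BP_{\mathrm{odd}}(BG)$, some multiple $v_1^ac$ is a sum of classes coming from cyclic $p$-subgroups of $G$.
\end{lemma}

\begin{proof}
Let $M$ be the cokernel of $\bigoplus_CBP_{\mathrm{odd}}(BC)\to BP_{\mathrm{odd}}(BG)$, where $C$ runs over the cyclic $p$-subgroups. It is a $BP_*BP$-comodule. By \cite{JY}, such a comodule is $v_1$-torsion if $E(1)_*\otimes_{BP_*}M=0$. The theory $E(1)$ is Landweber exact and is a summand of $KU_{(p)}$. So it suffices to show that
\[
\bigoplus_CKU_1(BC)_{(p)}\to KU_1(BG)_{(p)}
\]
is onto. These groups are torsion, and the Pontryagin dual map is the restriction
\[
\widetilde{KU}{}^0(BG,\ZZ_p)\to\prod_C\widetilde{KU}{}^0(BC,\ZZ_p).
\]
Its source embeds in the corresponding group for a Sylow $p$-subgroup $P$. By Atiyah's theorem \cite{Ati}, that group is $I(P)\otimes\ZZ_p$, where $I(P)$ is the augmentation ideal of the representation ring. Characters are determined by their restrictions to cyclic subgroups. Hence the dual map is injective.
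\end{proof}

\begin{theorem}\label{tSymplectic}
Let $G=\mathrm{PSp}_{2n}(\FF_9)$ with $n\ge2$, and let $p=3$. Then $\AM_3(V/G)\ne0$. In particular, $\CC(V)^G$ is not retract rational, and hence not stably rational.
\end{theorem}

\begin{proof}
We identify the $3$-elements of $G$ with the unipotent elements of $\mathrm{Sp}_{2n}(\FF_9)$. Two of them commute in $G$ if and only if they commute as matrices, since a unipotent matrix is not conjugate to its negative.

Fix a complete self-dual flag $F_\bullet$, and let $H\subset G$ be its stabilizer. The action on the plane $F_{n+1}/F_{n-1}$ gives a homomorphism
\[
\varphi\colon H\to B=\FF_9\rtimes(\FF_9^*)^2\subset\mathrm{PSL}_2(\FF_9).
\]
Let $S\subset H$ be the set of unipotent elements with a single Jordan block. In a basis adapted to the flag, these are the unipotent elements whose superdiagonal entries are all nonzero. In particular, $S$ misses $\ker\varphi$.

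A matrix that commutes with $s\in S$ is a polynomial in $s$, so it preserves $F_\bullet$. An element of $gSg^{-1}$ preserves only one complete flag, namely $gF_\bullet$. This proves condition (a) of Definition \ref{dIsolated}. A unipotent matrix that commutes with $s$ has the form
\[
1+c(s-1)+c'(s-1)^2+\cdots .
\]
It lies in $S$ if $c\ne0$, and in $\ker\varphi$ if $c=0$. So $S$ is isolated.

Choose a strictly upper triangular $\nu\in\mathfrak{sp}_{2n}(\FF_9)$ with all superdiagonal entries nonzero. The Cayley transforms
\[
g(c)=(1+c\nu)(1-c\nu)^{-1},\qquad c\in\FF_9^*,
\]
lie in $S$ and commute with each other. Moreover, $\varphi(g(c))\in\FF_9$ is a fixed nonzero multiple of $c$. Let $\alpha_0$ be given by $g(c_1),g(c_2)$, where $c_1,c_2$ is a basis of $\FF_9$ over $\FF_3$. Let $\alpha_1$ be trivial.

The squares in $\FF_9^*$ have norm one. So they act with determinant one on the plane $\FF_9\simeq\FF_3^2$. The product of two independent linear forms on this plane is therefore an invariant class in $H^2(\FF_9)$. As $[B:\FF_9]=4$, it extends to $B$. It is nonzero on $\mu t(\varphi\alpha_0)$, which gives (i) of Theorem \ref{tCriterion}.

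For $n\ge2$, the Schur multiplier of $G$ has order $2$, see \cite{Ste}. Hence $\rBP_2(BG)=H_2(G,\ZZ_{(3)})=0$, which gives (ii). The integer $n(3,e,2)$ is odd, so (iii) follows from Lemma \ref{lHeightOne}.
\end{proof}

The hypothesis $n\ge2$ is used for (ii). For $n=1$ the group is $A_6$, whose Schur multiplier has order $6$; Noether's problem for that group is treated in \cite{Sca}. We do not know whether $\AM_m(V/G)$ can be nonzero for a simple group $G$ and $m\ge4$. Nor do we know whether, for $m\ge4$, there is a linear quotient on which $\AM_m$ is the first nonzero invariant of the sequence.

\end{document}
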